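\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\Diff{\mathrm{Diff}}
\def\dv{\mathrm{div}}
\def\ord{\mathrm{ord}}
\def\proof{\noindent{\bf Proof. }}
\def\endproof{\hfill$\square$\bigskip}
\def\step#1{\medskip\noindent{\bf #1}}

\title{The case of equality in the Hertling conjecture in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the isolated singularities in three variables whose spectrum has variance equal to a twelfth of its width. Besides the semi-quasi-homogeneous ones there is exactly one other class, built on the simple elliptic singularities. For all remaining singularities the variance is smaller, as Hertling predicted. It follows that a surface singularity with the spectrum of a quasi-homogeneous one is semi-quasi-homogeneous.
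\end{abstract}

\def\abstractname{R\'esum\'e}
\begin{abstract}
Nous d\'eterminons les singularit\'es isol\'ees en trois variables pour lesquelles l'in\'egalit\'e de Hertling est une \'egalit\'e. Nous en d\'eduisons que la semi-quasi-homog\'en\'eit\'e d'une telle singularit\'e se lit sur son spectre.
\end{abstract}

\tableofcontents

\section{Introduction}

Steenbrink \cite{St} attached to an isolated singularity $f:(\C^{n+1},0)\to(\C,0)$ its spectrum. It consists of rational numbers $-1<\alpha_1\le\dots\le\alpha_\mu<n$, symmetric about $(n-1)/2$, and it is constant in $\mu$-constant families \cite{V}. Its variance is
$$V=\frac1\mu\sum_{i=1}^\mu\Big(\alpha_i-\frac{n-1}2\Big)^2.$$
Hertling \cite{H} proposed the following bound, and proved that quasi-homogeneous singularities attain it.

\begin{conjecture}\label{conj}
$V\le(\alpha_\mu-\alpha_1)/12$.
\end{conjecture}

M. Saito \cite{SM} treated irreducible plane curves. Br\'elivet \cite{Br} treated all plane curves, and showed that for them equality characterizes the semi-quasi-homogeneous germs. In four or more variables the conjecture is false, by examples of Becerra, Katzarkov and Lupercio \cite{BKL1} and of Ma (see \cite{BKL2}, and \cite{JKSY} for further families). The paper \cite{BKL2} proves the inequality for a class of Yomdin surfaces and asks about three variables in general.

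Here we obtain both halves of Br\'elivet's result in three variables, see Theorem \ref{main}. The inequality holds, but the case of equality is not the one suggested by curves. Equality holds exactly for the semi-quasi-homogeneous germs and for the germs \emph{of elliptic type} of Definition \ref{ell}, such as
$$(x^3+y^3+z^3)^2+(\text{a general form of degree }7).$$
We deduce that the spectrum of a surface singularity detects semi-quasi-homogeneity, see Corollary \ref{rigid}.

In section \ref{s2} we compute the variance on a resolution. The formula is close to the logarithmic Libgober--Wood formula of \cite{BKL2}; we derive it from the spectral genus of \cite{EF}.

In section \ref{s3} we rewrite it on a divisorially log terminal (dlt) model.

In section \ref{s4} we follow it along a minimal model program, which collapses the dual complex as in \cite{dFKX}. The result is a sum over the edges of this complex. It replaces the sum over the edges of the Eisenbud and Neumann diagram in \cite{Br}.

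In sections \ref{s5} and \ref{s6} we show that this sum is nonnegative.

In section \ref{s7} we find the singularities for which all the estimates are equalities.

We use freely the minimal model program for threefolds, adjunction and the vanishing theorems \cite{K,KM}.

\section{The variance on a resolution}\label{s2}

From now on $f$ is a polynomial in three variables, and $X$ is an affine neighbourhood of $0$ containing no other critical point. Put
$$\gamma=\alpha_1+1,\qquad H=\frac\mu2(\alpha_\mu-\alpha_1)-6\mu V .$$
Conjecture \ref{conj} says that $H\ge0$. \emph{Until Theorem \ref{main} we suppose $\gamma<1$.} For $0<s<1$ the colength of the multiplier ideal $\mathcal J(f^s)$ is the number of $i$ with $\alpha_i+1\le s$, see \cite{Bu}. So $\gamma$ is the log canonical threshold.

Let $Y$ be a normal threefold with a function $\phi$ and a $3$-form $\Omega$, which for us is a pull-back of $dx\wedge dy\wedge dz$. Suppose that outside $\phi=0$ the space $Y$ is smooth and $\Omega$ has no zero or pole. On a log resolution write $\dv\,\phi=\sum N_lB_l$ and $\dv\,\Omega=\sum(A_l-1)B_l$. For $U\subset\phi^{-1}(0)$ constructible, let $\chi_I$ be the Euler characteristic of the set of points over $U$ lying exactly on the $B_l$ with $l\in I$. Define
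$$\chi_\phi(U)=\sum N_l\chi_l,\qquad T_\phi(U)=\sum\frac{\chi_l}{N_l},\qquad Z(U)=\sum_I\frac{\chi_I}{\prod_{l\in I}A_l},$$
$$\kappa_\phi(U)=\sum A_l\chi_l-\sum_{l<l'}\frac{\gcd(N_l,N_{l'})^2}{N_lN_{l'}}\chi_{ll'} .$$
These numbers do not change under the blow-up of a smooth centre having normal crossings with the $B_l$. By weak factorization \cite{AKMW} they do not depend on the resolution. Each is the integral over $U$ of its values at points; integrals over varieties are always taken with respect to the Euler characteristic. The number $Z$ is the value at $0$ of the topological zeta function \cite{DL}. It does not depend on $\phi$, and it equals $1$ for the origin of $X$.

\begin{proposition}\label{res}
$H=\kappa_f(0)-T_f(0)-\gamma\mu$.
\end{proposition}

\proof
Let $\mathsf B(x)=6x^2-6x+1$, so that $\sum_{j=0}^{N-1}\mathsf B(j/N)=1/N$. A'Campo's formula \cite{AC} gives $\chi_f(0)=\mu+1$ and $T_f(0)=1+\sum\mathsf B(\{\alpha_i\})$. By symmetry of the spectrum,
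$$6\mu V=\frac\mu2+T_f(0)-1+24\tilde p,\qquad\tilde p=\sum_{\alpha_i<0}|\alpha_i|=\int_0^1\dim\OO/\mathcal J(f^s)\,ds .$$
So we must show that $24\tilde p=\chi_f(0)-\kappa_f(0)$.

Take a resolution which is an isomorphism over $X\setminus0$. The divisors $K=\sum(A_l-1)B_l$ and $L=\sum(A_l-N_l)B_l$ have compact support, and $Kc_2=0$ by the birational invariance of $\chi(\OO)$. Local vanishing and Riemann--Roch give
$$\dim\OO/\mathcal J(f^s)=\tfrac16Q^3-\tfrac1{24}Qp_1,\qquad Q=\sum\lfloor sN_l\rfloor B_l-\tfrac12K .$$
Here $p_1=L^2-2\bar c_2+\sum B_l^2$, with $\bar c_2$ the second logarithmic Chern class.

Put $b_l=\{sN_l\}-\frac12$. Then $Q=\Theta-\frac12L$, where $\Theta=\sum(N_l(s-\frac12)-b_l)B_l\equiv-\sum b_lB_l$ changes sign under $s\mapsto1-s$. Since $\int_0^1b_lb_{l'}ds=\gcd(N_l,N_{l'})^2/(12N_lN_{l'})$, we get
$$24\tilde p=-L\bar c_2-\sum_{l<l'}\frac{\gcd(N_l,N_{l'})^2}{N_lN_{l'}}\,LB_lB_{l'} .$$
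Finally $\bar c_2B_l=\chi_l$ for compact $B_l$, and $LB_lB_{l'}=-\chi_{ll'}$.
\endproof

\section{The points of a dlt model}\label{s3}

A \emph{model} is a projective birational morphism $Y\to X$, an isomorphism over $X\setminus0$, with $Y$ $\Q$-factorial and $(Y,E)$ dlt. Here $E=\sum E_j$ is the reduced exceptional divisor. Write
$$\dv f=F+\sum N_jE_j,\qquad K+E=\sum A_jE_j,\qquad u_j=A_j/N_j .$$
Since $X$ is smooth, $E$ supports an ample divisor.

A point of $E$ is \emph{simple}, \emph{double} or \emph{triple} according to the number of components through it. An \emph{edge} is a component $C$ of some $E_i\cap E_j$; it is a smooth curve. We order the indices so that its \emph{determinant} $\Delta=A_jN_i-A_iN_j$ is nonnegative, and we put $d=\gcd(N_i,N_j)$, a divisor of $\Delta$. Let $E_j^*$ be the set of simple points of $E_j$, and $C^*$ the set of double points of $C$.

At a triple point $E$ has normal crossings. At a double point $p$ the pair is $(\C^3,z_1z_2=0)/\frac1r(q_1,q_2,1)$ with $\gcd(q_1,q_2,r)=1$, see \cite[16.15]{K}. We call $r=r_p$ the \emph{order} of $p$. If $\dv\,\phi=aE_i+bE_j$ near $p$, a toric resolution gives
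\begin{equation}\label{double}
\chi_\phi(p)=T_\phi(p)=0,\qquad\kappa_\phi(p)=-\frac{r_p\,d_p(\phi)^2}{ab},\qquad Z(p)=\frac{r_p}{A_iA_j}.
\end{equation}
Here $d_p(\phi)$ generates the values of the linear form $(a,b)$ on the lattice $\Z^2+\Z\frac1r(q_1,q_2)$. It is also the number of points over $p$ in the cyclic cover of $C$, of degree $\gcd(a,b)$, defined by a root of $\phi$.

For $\phi=f$ this second description defines a divisor $d_p$ of $d$ for every $p\in C$, independent of the model. At a triple point $d_p$ is the gcd of the three multiplicities.

Let $q\in E_j^*$, and let $\rho_q$ be the Cartier index of $E_j$ at $q$. On the cyclic cover of degree $\rho_q$ the divisor $E_j$ becomes $\{s=0\}$. It is Gorenstein and klt, hence equal to $\C^2/\Gamma$ with $\Gamma\subset SL_2$, and $s$ is a smoothing of it. The pair $(E_j,\Diff)$ is $\C^2/\Gamma'$, with $\Gamma'/\Gamma$ cyclic of order $\rho_q$.

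Let $n_q-1$ be the Milnor number of $\C^2/\Gamma$; it vanishes except at finitely many points. Let $\varepsilon_q$ be the stringy Euler number of $(E_j,\Diff)$ at $q$. By \cite{Ba} it is the number of conjugacy classes of $\Gamma'$. If a plt blow-up of this surface germ extracts a curve $C$ of log discrepancy $\ell$, with different $\sum(1-1/r_p)p$, then
\begin{equation}\label{stringy}
\varepsilon_q=\frac1\ell\int_Cr_p .
\end{equation}

\begin{lemma}\label{simple}
Let $\dv\,\phi=NE_j$ near $q$, and put $\tau_q=NT_\phi(q)$. Then $\chi_\phi(q)=Nn_q/\rho_q$, $\kappa_\phi(q)=A_jn_q/\rho_q$, and
$$\tau_q\le A_jZ(q)\le\varepsilon_q\le\rho_qn_q .$$
If $n_q=1$ these are equalities. If $n_q>1$ and the monodromy $M$ of $s^{\rho_q}$ has no fixed vector in $H^2$, the first inequality is strict.
\end{lemma}

\proof
Write $\rho=\rho_q$. We may take $\phi=s^\rho$. Its Milnor fibre is that of $\C^2/\Gamma$, which gives $\chi_\phi$.

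Extract a $k$-th root of $\phi$, with $k$ sufficiently divisible. This multiplies $\kappa$ by $k$. Indeed the open stratum of $B_l$ is covered $N_l$ times, and $A_l$ becomes $kA_l/N_l$. A double stratum with gcd $e$ is covered $e$ times and resolves into $ke/(N_lN_{l'})$ double strata. Triple points contribute nothing. After this base change there is a simultaneous resolution \cite{Sl}, on which $\kappa=kA_jn_q/\rho$.

If $n_q=1$ the remaining assertions are toric. Suppose $n_q>1$. For an operator $M'$ with eigenvalues $e^{2\pi ix}$, $0\le x<1$, put $\mathsf t(M')=\sum\mathsf B(x)$. The group $\Gamma'/\Gamma$ induces an automorphism $\vartheta$ of the Dynkin diagram. On $H^0\oplus H^2$ we have $\tau_q=\rho\,\mathsf t(M)$ by A'Campo. We have $\varepsilon_q=\rho\,\mathsf t(\vartheta)\le\rho n_q$ by the McKay correspondence and Clifford theory. Moreover $M\in\mathcal W\vartheta$, with $\mathcal W$ the Weyl group, because $M$ and $\vartheta$ act in the same way on the homology of the link.

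We claim that $\mathsf t(M')\le\mathsf t(\vartheta)$ for $M'\in\mathcal W\vartheta$. After conjugation a general fixed vector of $M'$ is dominant. Let $J$ be the set of simple roots orthogonal to it. Then $M'=\vartheta$ on $J^\perp$, and $M'$ has no fixed vector in the span of $J$. For $k>1$ the mean of $\mathsf B$ over the primitive $k$-th roots of unity is $k^{-2}\prod_{p|k}(-p)\le1/6$. So on this span $\mathsf t(M')\le|J|/6$, while $\mathsf t(\vartheta)\ge|J|/4$. The only exception is when $J$ is one orbit of length $3$; then $M'$ has the eigenvalue $-1$ and $\mathsf t(M')<0$ on the span. This proves the claim, with strict inequality if $J\ne\emptyset$.

The smoothing is induced equivariantly from the semiuniversal deformation, which is quasi-homogeneous with positive weights. Give $s$ the weight for which the rescaled classifying map has a finite nonzero limit, and make the weighted blow-up. Let $E'$ be the new divisor, $C=E_j\cap E'$ and $U=E'\setminus C$. Let $u<u'$ be the ratios $A/\ord\,\phi$ for $E_j$ and $E'$. Along $C$ the pair is toroidal, and (\ref{stringy}) gives
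$$uZ(q)=\frac u{u'}\cdot u'Z(U)+\Big(1-\frac u{u'}\Big)\mathsf t(\vartheta).$$
The surface $U$ is a cyclic quotient of a noncentral fibre of the semiuniversal deformation, so its points have smaller $n$. Their vanishing cycles span an $M$-stable root subsystem. Correct $M$ by the Weyl group of this subsystem into an element $M'$ which preserves one of its bases. By induction on $n_q$ and by the claim,
$$\mathsf t(M)\le u'Z(U)\le\mathsf t(M')\le\mathsf t(\vartheta).$$
The lemma follows.
\endproof

Suppose that $(Y,E+F)$ is dlt. Apply (\ref{double}) also along $E_j\cap F$, where $d_p=1$ and $r_p=\rho_p=\tau_p$. Proposition \ref{res} becomes
\begin{multline}\label{dlt}
H=\gamma+\sum_j(u_j-\gamma)N_j\Big(\int_{E_j^*}\frac{n_q}{\rho_q}+(K+E+F)FE_j\Big)\\
-\sum_j\frac1{N_j}\int_{E_j^*}\tau_q-\sum_C\frac{\beta_C}{N_iN_j},\qquad\beta_C=\int_{C^*\setminus F}r_pd_p^2 .
\end{multline}

\section{A sum over the edges}\label{s4}

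Put $L_c=K+E+cF\sim_\Q-\sum(c-u_j)N_jE_j$. Choose a model $Y_0$ with $(Y_0,E+F)$ dlt and $L_1$ nef. Run the $(K+E)$-program over $X$ with scaling of $F$, until $L_\gamma$ is nef. Call the last model $Y_*$.

Each step has a \emph{time} $c\in(\gamma,1]$, and these times do not increase. At that step $(Y,E+cF)$ is log canonical, $L_c$ is nef, and the extremal ray $R$ satisfies $L_cR=0<FR$. The negativity lemma gives $u_j<c$ for all the components present at the step, and $u_j=\gamma$ for all those on $Y_*$.

We use the connectedness theorem \cite[6.6]{Am}. If the log canonical divisor of a log canonical pair is anti-ample for a contraction, then the log canonical centres meeting a given fibre have a unique minimal element, and each of them meets the fibre in a connected set.

\begin{lemma}\label{fibres}
A fibre $\Sigma$ of positive dimension of the contraction of $R$ is of one of two kinds.
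\begin{enumerate}
\item[(A)] It meets two components, with $E_iR>0>E_jR$ and $u_i<u_j$, and one edge $C$. Either $\Sigma=E_j$ is contracted to a simple point (\emph{type I}), or $\Sigma\cap C$ is a point $p$. In the second case either $E_j$ is contracted onto the image of $C$ (\emph{type II}), or $\Sigma$ is flipped (a \emph{flip at $p$}).
\item[(B)] It meets three components and contains one triple point, which becomes a double point on a surviving edge. Either $\Sigma$ is an edge, or it is a component contracted to a double point. After the step the simple points of the fibre lie on a single component.
\end{enumerate}
\end{lemma}

\proof
Some $E_jR$ is negative, so $\Sigma\subset E_j$. Since $L_cR=0$, some $E_iR$ is positive. By connectedness $\Sigma$ meets at most three components.

Suppose it meets two. Then $L_cR=0<FR$ gives $u_i<u_j$. If $C\subset\Sigma$, then $C$ has positive square on $E_j$, so $\Sigma=E_j$.

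Suppose it meets a third component $E_l$. If $E_lR\le0$, then $\Sigma$ is an edge in $E_j\cap E_l$. It is a fibre of a ruling of $E_j$ if $E_lR=0$, and otherwise it is flipped into $E_i$. If $E_lR>0$ and $\Sigma$ were a curve, each of its components would pass through the triple point. Adjunction on $E_j$ would then give $(K+E)R\ge0$. So $\Sigma=E_j$.
\endproof

An edge contained in a fibre of kind (B) disappears with \emph{type III}.

Near the image of $\Sigma$ choose a function $\phi$ with divisor $\sigma\sum(c-u_l)N_lE_l$, where $\sigma>0$ is minimal. The numbers $\chi_\phi,T_\phi,\kappa_\phi,Z$ of the fibre are the same before and after the step.

A fibre of kind (A) is called a \emph{transfer} on $C$. We attach to it
$$n=\chi_\phi(\Sigma),\qquad m=\sigma\Delta,$$
and a number $x$. This is $\int_Cr_p$ in type I, $r_p$ in type II, and the drop of $r_p$ in a flip. If $\dv\,\phi=aE_i+bE_j$, then $m=N_ja-N_ib$ and $cm=A_ja-A_ib$ are integers. For $u_i\le t\le u_j$ put
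$$y(c)=y_t(c)=\frac\Delta{c-t}=\frac{\Delta+ty(c)}c .$$
Finally put
$$\Xi(Y)=\sum_j\int_{E_j^*}\Big((u_j-\gamma)N_j\frac{n_q}{\rho_q}-u_jZ(q)\Big).$$

\begin{lemma}\label{transfer}
A transfer has the following properties.
\begin{enumerate}
\item[(1)] $n\ge1$. We have $x=ncm$, except perhaps in type I with three points of order $>1$.
\item[(2)] If $p\in(\Sigma\cap C)\setminus F$, then $r_pd_pd_p(\phi)$ divides $m$.
\item[(3)] If $\phi$ has order $l$ on some arc through $\Sigma$, then $ty(c)\ge m/l$. In particular $ty(c)\ge m/n$.
\item[(4)] It lowers $\Xi$ by at least
$$\frac nm\big((u_j-\gamma)y_{u_j}(c)-(u_i-\gamma)y_{u_i}(c)\big)+\frac x{cN_iN_j},$$
with equality for the general fibre of type II.
\end{enumerate}
A fibre of kind (B) does not raise $\Xi$.
\end{lemma}

\proof
In types I and II the image is a simple point $q$, and $a=\rho_q$, $n=n_q$.

In a flip, $\Sigma$ is a tree of curves through $p$. On $E_j$, raise the coefficient of one of them in the different to $1$. The log canonical divisor stays negative on this curve, so its different has degree $<2$. The point $p$ contributes at least $1$, and any other nonzero coefficient is at least $1/2$. Hence $\Sigma\setminus p$ is a disjoint union of affine lines, on each of which the local type of $Y$ is constant outside one point. Integrals over $\Sigma\setminus p$ are sums over these points.

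In all cases $n\ge1$, and at some point the Milnor fibre of $\phi$ has only even cohomology, of rank at most $n$. By A'Campo's formula there is an arc with $l\le n$.

(1) By minimality of $\sigma$, the cover defined by a root of $\phi$ is irreducible. The connectedness theorem on this cover shows that the induced cover of $C$ is connected over $\Sigma\cap C$. So $d_p(\phi)=1$ in flips and in type II. In type I the curve $C$ is rational, with at most three points of order $>1$. If there are at most two, the cover is totally ramified at them, and trivial if there are fewer. The invariance of $\kappa_\phi$ now reads $n(A_j/b-A_i/a)=x/(ab)$.

(2) The determinant of the forms $(N_i,N_j)$ and $(a,b)$ on the lattice of $p$ is $\pm m/r_p$.

(3) By the base point free theorem $L_c$ is semiample. So some $\psi\in\OO_X$ equals $\phi^k$ times a unit near $\Sigma$. The log canonical threshold of $\psi$ is at least $1/\ord_0\psi$. Thus $ka\le A_i\ord_0\psi\le A_ikl$. This is the assertion for $t=u_i$, and $ty_t(c)$ increases with $t$.

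(4) The first term is the change in the terms $n_q/\rho_q$. Let $z,z'$ be the values of $Z$ on the simple points of the fibre before and after the step. Then $z'=z+x/(A_iA_j)$. So $u_iz'-u_jz\ge x/(cN_iN_j)$ is equivalent to each of
$$A_iz'\le\frac{ax}{cm},\qquad A_jz\le\frac{bx}{cm}.$$
Lemma \ref{simple} and (1) give the first in type II and the second in a flip. In type I the curve $C$ has log discrepancy $cm/a$ over the image of $E_i$, so $\varepsilon_q=ax/(cm)$ by (\ref{stringy}), and Lemma \ref{simple} applies again.

In kind (B) the fibre has no simple point on one side of the step, so $\chi_\phi=T_\phi=0$. If simple points appear, their $Z$ is therefore nonnegative by Lemma \ref{simple}. If $E_j$ is contracted to a double point, the Milnor fibre of $\phi$ there has $H_2=0$. It cannot contain a sphere of square $-2$, so $n_q=1$ on $E_j^*$ and $Z(E_j^*)=0$.
\endproof

An edge $C$ of $Y_0$ with $\Delta>0$ disappears at some time $c_0>u_j$. For $c_0\le c\le1$ let $\Lambda(c)=L_cC$, computed on a model where $L_c$ is nef. Put $\Lambda(c)=0$ for $c<c_0$. This function is nondecreasing. Its only possible jump is $\Lambda_0=\Lambda(c_0)$, which vanishes unless $C$ has type II. Define
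$$G(t)=(1-t)\int_{[c_0,1]}y(c)^2d\Lambda(c)+\sum\frac nm\Delta y(c),\qquad h=\sum\frac xc,$$
$$\Phi_C(t)=G(t)+h-\beta_C .$$
The sums run over the transfers on $C$, those of type II being integrated over $C^*$.

In type II we have $\int_{C^*}1/r_p=c_0FC-\Lambda_0$ on the last model containing $C$, and $n/m=c_0n^2/r_p$. So these fibres contribute to $G$ the function $\Delta c_0y(c_0)$ times a constant which is at least $c_0FC-\Lambda_0$. We also have
\begin{equation}\label{mono}
(1-t)y(c)^2-\Delta cy(c)=(1-c)\big(y(c)^2+\Delta y(c)\big).
\end{equation}
Hence $G$ is nonnegative and nondecreasing in $t$.

\begin{proposition}\label{sum}
We have
$$H\ge\sum_{\Delta>0}\frac1\Delta\int_{u_i}^{u_j}\Phi_C(t)\,dt .$$
If equality holds, then:
\begin{enumerate}
\item[(a)] $\tau_q=A_jZ(q)$ at all the simple points of $Y_0$;
\item[(b)] $Y_*$ has no triple point, and its edges are elliptic curves disjoint from $F$ with all $r_p=1$;
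\item[(c)] every transfer has type II, with $FC=0$ and $(1-c_0)\Lambda_0=0$.
\end{enumerate}
\end{proposition}

\proof
We estimate the terms of (\ref{dlt}) on $Y_0$.

Let $\Delta=0$. Then $(A_i,A_j)$ is a multiple of $(N_i,N_j)/d$. At a double point the invariance of $\Omega$ gives $A_iq_1+A_jq_2\equiv-1\pmod r$. So $d_p=d/r_p$ and $\beta_C=-d^2L_1C\le0$.

Let $u_j>\gamma$, and put $P(c)=N_jL_c^2E_j$. This function is continuous, it vanishes for $c$ near $u_j$, and $P'=2N_jL_cFE_j$. From $L_c\equiv(c-u_j)F+\sum_l(u_l-u_j)N_lE_l$ we get
$$\tfrac12(c-u_j)P'(c)-P(c)=\sum_{C\subset E_j}\pm\Delta\Lambda(c),$$
with the sign $+$ when $E_j$ is the component through $C$ with the larger $u$. Solving this differential equation gives
$$N_jL_1FE_j=\sum_{C\subset E_j}\pm\frac{1-u_j}\Delta\int y_{u_j}(c)^2d\Lambda(c).$$

By Lemma \ref{simple} the terms in $n_q/\rho_q$ and $\tau_q$ add up to at least $\Xi(Y_0)$. Lemma \ref{transfer} bounds $\Xi(Y_0)-\Xi(Y_*)$ from below. On $Y_*$ each edge has $\int_{C^*}r_p\ge\int_{C^*}1/r_p=\gamma FC\ge0$. Since $Z(E)=1$, it follows that $\gamma+\Xi(Y_*)\ge0$, with equality only under (b).

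Now $1/(N_iN_j)=(u_j-u_i)/\Delta$, so
$$H\ge\sum_{\Delta>0}\frac1\Delta\Big((u_j-\gamma)G(u_j)-(u_i-\gamma)G(u_i)+(u_j-u_i)(h-\beta_C)\Big).$$
We conclude because $G$ is nondecreasing and $u_i\ge\gamma$. Equality forces $G$ to be constant, which gives (c).
\endproof

\section{Special points and flat edges}\label{s5}

Fix an edge with $\Delta>0$ and a number $t\in(u_i,u_j)$. Put
$$\xi=1/c_0,\qquad y_0=y(c_0),\qquad w=ty_0,\qquad\text{so that }y_0=\xi(\Delta+w).$$
By adjunction $\Lambda(c)=-\chi(C)+\sum_p\lambda_p(c)$. Here $\lambda_p(c)=1$ at a triple point, and
$$\lambda_p(c)=1-\frac{1-kc}r\le1$$
at a double point of order $r$ where $F$ has intersection number $k/r$ with $C$. The integer $k$ is a multiple of $d_p$. The steps are crepant for $L_c$, so $\lambda_p(c)$ is continuous. A flip at $p$ lowers $r$, hence does not lower $k$. So $\lambda_p(c)$ is concave.

From now on $r_p$ is the order on $Y_0$, and we write $\lambda_p=\lambda_p(1)$, $\Lambda=\Lambda(1)$, $\beta=\beta_C$. The \emph{special points} are those with $\lambda_p>0$. They are of two sorts.

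A \emph{corner} lies on a third component of $E+F$ on $Y_0$. It has $\lambda_p=1$, and we write its order as $\infty$. Let $c_p$ be the time at which it ceases to be a triple point, or $c_p=1$ if it lies on $F$. By Lemma \ref{fibres}(B) and continuity, $k_p=\xi_p=1/c_p$ is an integer multiple of $d_p$.

An \emph{orbifold point} has $r_p>1$. It is \emph{untouched} if there is neither a flip nor a fibre of type II at $p$. Otherwise take the first such transfer, call its time $c_p=1/\xi_p$, and put $k_p=nm/r_p$. For a flip this is the new value of $k$. Lemma \ref{transfer} gives
\begin{equation}\label{first}
d_p\mid k_p,\qquad\xi_p\ge k_p\quad(\xi_p\ge k_p/\lambda_p\text{ for a flip}),\qquad\xi_p\,ty(c_p)\ge r_pd_p^2 .
\end{equation}
Corners count as touched. In type II the general fibre gives $d\mid\xi$ and $w\ge\xi$.

If $C$ is rational with three special points, the three local monodromies of the cover defined by $f$ have sum zero. So any two of the three $d_p$ have the same gcd, which we call $e$.

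To a corner we attach its \emph{charge}
$$R_p=\Big(1-\frac1{d_p}\Big)\min\Big\{y(c_p),\ \frac32k_p\,ty(c_p)\Big\}.$$

We call $C$ \emph{essential} if $\Lambda>0$, and \emph{flat} if $\Lambda=0$. A flat edge has a corner, since otherwise $E_lC=0$ for all $l$. So it is rational with orders $(\infty,\infty)$ or $(2,2,\infty)$. All its $c_p$ equal $c_0$, because $\Lambda(c)\ge0$. In the first case $\beta=0$ and $\Phi_C\ge0$.

\begin{lemma}\label{flat}
If $C$ has orders $(2,2,\infty)$ and corner $p$, then $\Phi_C\ge-R_p$.
\end{lemma}

\proof
If $\beta>0$, then $d_p=e$, and either $d=e$, $\beta=3e^2$, or $d=2e$, $\beta=6e^2$. Also $\xi=k_p\ge e$.

Suppose there is a flip at a point of order $2$, or else that $C$ has type I. For this transfer put $\varrho=n\xi/m$. Then $\varrho w\ge\xi$ and $G\ge\varrho d(d+w)\ge\varrho d^2+de$. So $\beta-G\le\eta e^2$, where $\eta=2-\varrho$ or $\eta=4-4\varrho$. In both cases $\eta\le1/\varrho$. For the flip $\varrho=1$ and $h\ge e$; otherwise $h\ge4e$. Hence
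$$-\Phi_C\le e(e-1)/\varrho\le(1-1/e)\xi w\le R_p .$$

In the remaining case $C$ has type II and no flip at the points of order $2$. Then $h\ge3\xi\ge3d$, so $-\Phi_C\le3d^2(1-1/e)$. One point of order $2$ has $d$ points above it, so $\xi w\ge2d^2$ by (\ref{first}), and $y_0\ge3d^2$.
\endproof

\begin{lemma}\label{chain}
If $\Phi_C\ge\sum_{\rm corners}R_p$ on every essential edge, then the sum in Proposition \ref{sum} is nonnegative.
\end{lemma}

\proof
Fix $t$ different from all the $u_j$, and consider the edges with $u_i<t<u_j$. A triple point lies on none or on two of them. Start from an edge $(2,2,\infty)$ whose corner has $d_p>1$, and so is a triple point. Pass to the other edge through it, and continue as long as this edge has orders $(\infty,\infty)$. Along this path $d_p$ and $c_p$ are constant, hence so is $R_p/\Delta$.

Suppose the path ends at another edge $(2,2,\infty)$. On each of its edges $\sum N_lE_lC=\sum A_lE_lC=0$. So the vector $(\Delta\,E_lC)_l$ is a sum over the triple points of $C$. Each term is the linear relation between the three vectors $(A_l,N_l)$, with the $2\times2$ minors as coefficients. The two edges through a triple point give opposite relations. Thus $\sum\Delta C$ has degree zero on every $E_l$, which is impossible.

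So the path ends at a corner of an essential edge, and different paths end at different corners. Now apply Lemma \ref{flat}.
\endproof

\section{The essential edges}\label{s6}

\begin{proposition}\label{ess}
On an essential edge, $\Phi_C\ge\sum_{\rm corners}R_p$.
\end{proposition}

\proof
If $c_0=1$, then $C$ has type II, $d=1$ and $h\ge\beta$, and we are done. Suppose $c_0<1$.

\step{Step 1: early points.}
Call a touched point \emph{early} if $k_p=1$; then $d_p=1$. Let $p$ be an early orbifold point, of order $r'$ after its first flip. Forget this flip, and redefine $\lambda_p(c)$ as $1-(1-c)/r'$ on $[c_p,1]$. The integral in $G$ grows by $\Delta y(c_p)/r_p$, which is the forgotten term of $G$. Both $h$ and $\beta$ lose $r_p$. So we may treat all early points as corners. They have no charge.

\step{Step 2: gains and costs.}
Put $\delta_p=\lambda_p-\lambda_p(c_0)$, so that $\Lambda=\Lambda_0+\sum\delta_p$. Put $\omega(c)=(1/c-1)ty(c)$, a decreasing function. By concavity,
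$$(1-t)\int y^2d\lambda_p\ge(1-t)\delta_py_0y(c_p)=\delta_py_0\big(\xi_p\Delta+\omega(c_p)\big).$$
We have $\beta=-d^2\Lambda+\sum(r_pd_p^2-d^2/r_p)$, summed over the orbifold points. For an untouched point put $k_p=\xi$ in type I and $k_p=0$ in type III. Then $h\ge\sum(r_p-1/r_p)k_p-\xi\Lambda_0$. In type II, from $d\mid\xi$ and $w\ge\xi\ge2$,
$$(1-t)y_0^2-\Delta c_0y_0-\xi+d^2\ge y_0\big(\xi d+\omega(c_0)-1\big),\qquad\omega(c_0)\ge2 .$$
Adding up, we obtain
\begin{equation}\label{basic}
\Phi_C-\sum R_p\ge g\,dy_0+U+M_0-\sum\epsilon_p ,
\end{equation}
where
$$g=\xi\Lambda_0+\sum\xi_p\delta_p,\qquad U=y_0\Big(\Lambda_0(\omega(c_0)-1)+\sum\delta_p\omega(c_p)\Big)\ge0 .$$
The term $M_0$ is $n\Delta y_0/m\ge\Delta y_0/w\ge\Delta\xi$ in type I, and $0$ otherwise. At a corner $\epsilon_p=R_p$, and at an orbifold point
$$\epsilon_p=r_pd_p^2-d^2/r_p-(r_p-1/r_p)k_p\le(r_p-1/r_p)(d_p^2-k_p).$$
A flip at a point of order $2$ has $n=1$ and contributes at least $3d_p^2$ to $G$. For such a point we take $\epsilon_p=0$.

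Call $\theta_p=\epsilon_p/(dy_0)$ the \emph{cost} of $p$. It suffices to show $\sum\theta_p\le g$. We have $g\ge\Lambda$, and $g\ge2\Lambda$ if there is no early point. For a touched orbifold point (\ref{first}) gives
\begin{equation}\label{touched}
y_0\ge(r_p+1)d_p^2,\qquad\omega(c_p)\ge r_pd_p(d_p-1).
\end{equation}
Hence every touched point has $\theta_p\le\lambda_p(1-1/d_p)/d\le\lambda_p/4$.

Let $p_0$ be a touched point with $c_p$ maximal. Then $g\ge\xi_{p_0}\Lambda$. In types I and III we have $U\ge\Lambda y_0\omega(c_{p_0})$. In type II this holds with a factor $3/4$ if $\omega(c_0)\ge4$. On the other hand $\epsilon_{p_0}\le\omega(c_{p_0})$ at an orbifold point. At a corner $\epsilon_{p_0}\le\frac32\omega(c_{p_0})$, and $\Lambda\ge1/6$. So we have:

\smallskip
$(*)$ If $\Lambda\ge5/32$, then $U$ absorbs the cost of $p_0$ in two cases: when a touched orbifold point has $d_p>1$, and when the type is I or III and $\Lambda y_0\ge3/2$.

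\step{Step 3: type I with three final points of order $>1$.}
Let $q$ be the image of $E_j$, with groups $\Gamma\subset\Gamma'$. A plt blow-up of $\C^2/\Gamma'$ is a weighted blow-up. It is toric unless $\Gamma'$ is nonabelian and the weights are equal. So $C=\PP^1/\Gamma'$, and its cover defined by $\phi$ is $\PP^1/\Gamma$.

Let $\hat\Gamma\subset SL_2$ be the binary polyhedral group with the same image in $PGL_2$ as $\Gamma'$. The log discrepancy of $C$ is $2/|\Gamma'\cap\C^*|$, so $\iota=c_0m$ equals $[\hat\Gamma:\Gamma]$. We have $M_0/(dy_0)\ge n/(\iota\xi)$.

Since $\Gamma'$ is nonabelian, the equation of $\C^2/\Gamma$ contains the square of one of three semi-invariant coordinates. Lift the other two to semi-invariant functions on the smoothing. Their common zeros give an arc on which $\phi$ has order at most $2$. So $w\ge m/2\ge r_pd_p/2$ for untouched $p$, and if $\theta_p>0$ then
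$$\theta_p\le\lambda_p\frac{2(r_p+1)}{r_p+2}\Big(\frac1\xi-\frac1{d_p^2}\Big).$$

Suppose $\PP^1\to\PP^1/\Gamma$ has ramification index $s>1$ above $p$. Then $r_pd_p(\phi)$ is $s\iota$ if $-1\in\Gamma$, and otherwise it is $s\iota/2$ with $s\ge3$. Lemma \ref{transfer}(2) gives $d_p\le2\xi/3$, so $\theta_p\le2\lambda_p/9$.

The image of $\Gamma$ in $PGL_2$ is normal in that of $\Gamma'$, with cyclic quotient. So the points with $s=1$ are as follows:
\begin{center}
\begin{tabular}{l|c|l}
one point of order $2$&$\iota=2$&$n\ge5$\\
two points of order $2$&$\iota=2$&$n\ge4$\\
two points of order $3$&$\iota=3$&$n=5$\\
two points of order $2$&$\iota=4$&$n\ge3$, final orders $(2,2,n)$.
\end{tabular}
\end{center}
If only one of them is untouched, $M_0$ absorbs its cost. If two are, share $M_0$ equally. In the second row no cost remains. In the third row at most $\frac7{30\xi}-\frac{16}{15\xi^2}<\frac16$ remains for each. In the last row $\Lambda>0$ forces a fourth special point, so $\Lambda(c_0)=0$ gives $\xi\ge n$, and at most $\frac3{8\xi}\le\frac18$ remains.

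Thus, after spending $M_0$, untouched points also have $\theta_p\le\lambda_p/4$. If one has positive cost, then $\xi\ge3$ and $d_p,w\ge2$, so $y_0\ge12$.

\step{Step 4: small edges.}
Call $C$ \emph{small} if it is rational, has no corner, and either $\sum r_p\le26$ or its orders are $(2,3,r)$ with $r\le95$. Then $\xi\ge2$ and $h\ge0$. By continuity we may take $t$ irrational.

Let $v$ be the monomial valuation along $C$ with $v(f)=1$ and log discrepancy $t$. The graded pieces of $\OO_X$ for $v$ are indexed by the lattice points $(a,b)=\eta\,(c(N_i,N_j)-(A_i,A_j))$, of value $\eta(c-t)$. On each model containing $C$, such a piece embeds into the sections of $-aE_i-bE_j$ on $C$. This divisor has degree $\eta L_cC$.

For a nonzero piece of positive value, the model $Y_0$ gives $\eta\ge0$; the line $\eta=0$ is negligible below. Next restrict a function with initial exponent $(a,b)$ to $E_j$, after dividing by the equation of $E_j$ to the right power. Its exponents $(a_1,b_1)$ along $C$ satisfy $a_1\ge a$ and $b_1\le b$. The curves of the last ray $R$ cover $E_j$, so $-(aE_i+bE_j)R\ge-(a_1E_i+b_1E_j)R\ge0$. This means $c\ge c_0$.

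Counting lattice points gives $\mathrm{vol}(v)\le\Delta^{-1}\int y^2d\Lambda$. At a smooth point $t^3\mathrm{vol}(v)\ge27$, by the inequality between multiplicity and log canonical threshold \cite{dFEM}. With (\ref{mono}) we get
$$G\ge(1-c_0)\int y^2d\Lambda\ge27d\,\xi^2(\xi-1).$$

A touched point has $d_p\le\xi$. An untouched point has $r_pd_p\le m$, where $m\le4\xi$ in the case of Step 3 and $m\le\xi x$ otherwise. So $\beta\le d\sum r_pd_p\le2d\xi\sum r_p$. This settles $\sum r_p\le26$.

For orders $(2,3,r)$, the four possible values of $(d/d_1,d/d_2)$ give $\beta\le rd_3^2+5dd_3$. If the third point is touched, then $h\ge rd_3$ and $\beta-h\le(r+10)d(\xi-1)\le G$. If it is not, then $rd_3\le(r+3)\xi$. Another point is then flipped, so $\xi\ge3$, and $\beta\le104d\xi\le G$.

From now on $C$ is not small. If $\Lambda<5/14$, then $C$ is rational with three special points. In all cases $\Lambda\ge5/32$.

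\step{Step 5: the case where all $\theta_p\le\lambda_p/4$.}
We suppose here that untouched points have no cost or are those of Step 3. If $C$ is irrational then $\sum\lambda_p\le\Lambda$ and we are done. Otherwise $\sum\lambda_p=\Lambda+2$.

Suppose there is an early point. The total cost is at most $(\Lambda+1)/4$, which suffices if $\Lambda\ge1/3$. There remain the orders $(2,r,\infty)$ with $3\le r\le5$, and $e=1$. If the point of order $2$ has positive cost, then $d_1=d$, so $d_2=1$ and the second point has none. A single cost $\lambda_p/4$ is at most $\Lambda$.

Suppose there is no early point. We are done if $\Lambda\ge2/7$. Otherwise there are three special points, at most one corner, and the largest order is at least $12$. If no orbifold point has positive cost, the total is at most $1/4\le2\Lambda$. If one has, $(*)$ applies, and it remains to see that
$$\Lambda+2-\lambda_{p_0}\le4\xi_{p_0}\Lambda .$$
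If $p_0$ is a corner or is flipped, this follows from $\xi_{p_0}\ge2/\lambda_{p_0}$ and $\Lambda\ge1/7$. Otherwise the type is II and all $c_p$ equal $c_0$. We then choose $p_0$ with $\lambda_{p_0}\ge11/12$, and use $7\Lambda\ge13/12$.

\step{Step 6: the other untouched points.}
It remains to treat an untouched point $p_1$ in type III, or in type I with at most two final orders $>1$. The curve $C$ is rational. Choose a second special point $p_2$ so that all the others have final order $1$; in type III it is the remaining triple point. Call $p_1,p_2$ the \emph{poles}, and index their data by $1,2$.

Let $b\ge1$ be the sum of the final values of $k$ at the other special points, and put $\nu=b/\xi$. From $\Lambda(c_0)=0$ we get $\nu=1/r_1$ in type III. In type I we get $\nu\le1/r_1+1/r'$, where $r'$ is the final order of $p_2$. There $nm=\xi(r_1+r')$ and $m\ge r_1d_1$, so
$$\xi w\ge\frac{r_1^2d_1^2}{r_1+r'},\qquad\xi r_1\ge\frac{r_1^2d_1}{r_1+r'} .$$
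Put $\epsilon'_p=r_p(d_p^2-k_p)$ at orbifold points and $\epsilon'_p=R_p$ at corners. For untouched $p$ it follows that
\begin{equation}\label{pole}
\epsilon'_p\le\frac{d_p^2}\nu+\Big(1-\frac1{d_p}\Big)\xi w,\qquad\theta_p\le\Big(1-\frac1{r_p^2}\Big)\max\Big\{\frac1b,\frac14\Big\}.
\end{equation}
In type III the term in $w$ is absent.

Suppose there are at least four special points, so that $b\ge2$.
\begin{itemize}
\item With two or more early points, every other point costs at most $1/2\le\lambda_p$. The total is at most $\Lambda$.
\item With exactly one early point, $b\ge3$. Every other point costs at most $\lambda_p-1/4$. One of them is not a pole, so it is flipped or a corner, and it costs at most $\lambda_p-1/2$. The total is at most $\Lambda$.
\item With no early point, $b\ge4$. The total is at most $(\Lambda+2)/4+1/8$, and this is at most $2\Lambda$ because $\Lambda\ge5/14$.
\end{itemize}

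\step{Step 7: three special points $p_1,p_2,q$.}
Now $\beta=\sum r_pd_p^2-d^2$ and $h\ge\sum r_pk_p$. So we have the variant of (\ref{basic})
\begin{equation}\label{three}
\Phi_C-\sum R_p\ge gd\xi(d+w)+U+M_0+d^2-\sum\epsilon'_p .
\end{equation}
By (\ref{touched}), $(*)$ holds for $\epsilon'_{p_0}$ too. We claim that $g\ge1/4$ implies
\begin{equation}\label{dpart}
gd^2\xi+d^2\ge d^2/\nu ,
\end{equation}
that is, $g\ge(1-\nu)/b$. If $q$ is early, then $g\ge\delta_q=1-\nu$. Otherwise $b\ge2$, and we may suppose $\nu<1/2$. If $p_2$ is early and $\Lambda\ge1/4$, then $g\ge\Lambda+\delta_q\ge3/4-\nu$. If no point is early, then $g\ge\max\{5/16,\,2-4\nu\}$. This proves the claim except for orders $(2,3,\infty)$ with $p_2$ early, where we shall not use it.

\emph{Type III.} Here $p_0=q$ and $g\ge1/2$. By $(*)$, $U$ absorbs $\epsilon'_q$: if $q$ is a charged corner, then $\Lambda\ge1/2$ and $y_0\ge4$. Further $\epsilon'_1\le d^2/\nu$ and $\epsilon'_2\le\frac38d\xi w$. We conclude by (\ref{three}) and (\ref{dpart}).

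\emph{Type I.} We may suppose $d_1\ge2$, since otherwise, after exchanging the poles if necessary, the untouched points have no cost and Step 5 applies. We first treat two particular cases.

Let $d=e=2$, so that $\xi\ge2$ and $b\ge2$. If only $p_1$ is untouched, the last transfer contributes to $h$ a multiple of $2r_1$ larger than $2r_1$. This absorbs $r_1d_1^2$. If both poles are untouched, it contributes $br_1r_2\ge4(r_1+r_2)-8$, and $M_0\ge4/\nu$. Their sum is at least $4(r_1+r_2)-4\nu=\sum_{1,2}(r_pd_p^2-d^2/r_p)$. In both cases no cost remains at the untouched points, and Step 5 applies.

Let the orders be $(2,3,\infty)$ with an early corner. Then $d=2,3,6$ and $\beta=10,12,-6$ respectively. In the first two cases $h\ge r_1d_1=6$ and $G\ge d(d+w)(\frac16+\frac1w)\ge2d$, which suffices.

In all the other cases $g\ge1/4$, and (\ref{dpart}) holds. Let us check that $U$ absorbs $\epsilon'_{p_0}$. By $(*)$ we need only consider a charged corner $p_0$, and show $\Lambda y_0\ge3/2$. The case $d=2$ has been treated. If $d=3$, then $\xi\ge3$ and $y_0\ge9$. If $d\ge4$, then $y_0\ge4\xi\ge8$, which suffices unless the orders are $(2,3,\infty)$. For these orders $\xi\ge3$ if an orbifold point is flipped, and $\xi=b/\nu\ge12/5$ if not.

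Let $p_3$ be the special point other than $p_0,p_1$. We have
$$\epsilon'_1+\epsilon'_3\le\frac{d^2}\nu+\Delta\xi+\Big(2-\frac1{d_1}-\frac1{d_3}\Big)\xi w .$$
If $p_3$ is touched, this comes from (\ref{pole}), (\ref{first}) and the definition of the charge. If it is untouched, use (\ref{pole}) with $d_1^2+d_3^2\le d^2+e^2$ and $e\le b$.

Since $M_0\ge\Delta\xi$, it remains to show that $(2-1/d_1-1/d_3)/d\le g$. If $e=1$, then $d\ge d_1d_3$ and the left side is at most $1/4$. If $e=2$, then $d\ge4$ and it is at most $5/16\le2\Lambda$. If $e\ge3$, it is at most $4/9\le3\Lambda$. As $g\ge e\Lambda$, the proof is complete.
\endproof

\section{The case of equality, Hertling conjecture}\label{s7}

Propositions \ref{sum} and \ref{ess} and Lemma \ref{chain} give $H\ge0$. If $H=0$, conditions (a), (b), (c) of Proposition \ref{sum} hold.

\begin{lemma}\label{orbifold}
Suppose $H=0$. Then on $Y_*$ the divisor $F$ is nef, all $n_q$ equal $1$, and $E+F$ has normal crossings in the orbifold charts. The dual graph of $E$ is a tree.
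\end{lemma}

\proof
By (b), $E+F$ has no triple point on $Y_*$. Suppose the same holds after some step. A fibre of kind (B) would leave an edge meeting $F$. So by (c) the step has type II with $FC=0$, and $E+F$ had no triple point before it. As a flat edge has a corner, $\Lambda_0>0$, and the time is $1$.

Thus $Y_0\to Y_*$ is a morphism, crepant for $L_1$ and an isomorphism outside $F$. On $Y_*$ the divisor $L_1\equiv(1-\gamma)F$ is nef, and each pair $(E_j,\Diff(E-E_j+F))$ is plt. At $q\in E_j\cap F$ the divisor $F$ cuts a Cartier divisor on $\C^2/\Gamma$. It is smooth by the plt property, so $n_q=1$.

Let $Y$ be the preimage in $Y_*$ of a small ball, and use rational coefficients. Since $Y\setminus E$ has the homotopy type of $S^5$, we have $H^1(E)=H^1(Y)=0$. So the dual graph is a tree. By Mayer--Vietoris $H^3(Y)=H^3(E)$ then injects into $\bigoplus H^3(E_j)$.

Let $S$ be the finite set where $n_q>1$. The group $H^2(Y\setminus S)$ is spanned by the classes of the $E_j$, which extend to $Y$. So for $q\in S$ the group $H^3_q(Y)$ injects into $H^3(Y)$. Its map to $H^3(E_j)$ factors through $H^3_q(E_j)$, which is zero because $E_j$ has quotient singularities. Hence the link of $q$ in $Y$ has $H^2=0$.

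The link of $q$ in $E_j$ is a rational homology sphere. The Gysin and Wang sequences now show that $M$ has no fixed vector in $H^2$. By Lemma \ref{simple} this contradicts (a). So $S$ is empty.
\endproof

\begin{proposition}\label{one}
If $H=0$ and $E$ is irreducible on $Y_*$, then $f$ is semi-quasi-homogeneous in suitable coordinates.
\end{proposition}

\proof
We degenerate to the cone over $E$, as in \cite{LX}. By vanishing, the graded ring of $\OO_X$ for $\ord_E$ is the ring of sections of the powers of the orbifold conormal bundle of $E$. Its spectrum $X_0$ is obtained by contracting the zero section of the normal bundle.

Along the zero section this bundle has the same local models as $(Y_*,E)$, and the same relation $K+E\sim AE$. So $X_0$ is an isolated Gorenstein singularity. Its minimal log discrepancy is given by the same toric computation as that of $X$, and equals $3$. A singular Gorenstein terminal point has a divisor of discrepancy $1$ by \cite{Ma}. Hence $X_0$ is smooth.

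The graded ring is therefore a polynomial ring, and lifts of its three generators are coordinates in which $\ord_E$ is monomial. The initial form of $f$ has an isolated singularity, because $F\cap E$ is smooth in the charts.
\endproof

Let $g(x,y,z)$ be a quasi-homogeneous polynomial with an isolated singularity, of weights $(1,1,1)$, $(1,1,2)$ or $(1,2,3)$ and of degree $3$, $4$ or $6$ respectively. By \cite{SK} these are the simple elliptic hypersurface singularities.

\begin{definition}\label{ell}
The germ $f$ is \emph{of elliptic type} if in suitable coordinates
$$f=P(x,y,z,g(x,y,z)),$$
with $g$ as above and $P(x,y,z,u)$ a convergent series with the following property. For some rational weight $\theta>\deg g$ of $u$, the part $P_0$ of lowest weight contains a monomial $u^k$ with $k\ge2$, and $g=P_0=0$ is an isolated complete intersection singularity in $\C^4$.
\end{definition}

An example is $g^k+g'$, where $g'$ is a general quasi-homogeneous polynomial of degree $>k\deg g$.

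For $\theta\ge\deg g$ let $v_\theta$ be the valuation induced by these weights on $\C\{x,y,z,u\}/(u-g)$. For $\theta>\deg g$ its graded ring is $\C[x,y,z,u]/(g)$. On the weighted blow-up of the origin, the $v_\theta$ are the monomial valuations along the elliptic curve where the exceptional divisor meets $g=0$. Up to scaling they are exactly the log canonical places of $(X,\dv\,g)$ over $0$.

\begin{proposition}\label{several}
If $H=0$ and $E$ is reducible on $Y_*$, then $f$ is of elliptic type.
\end{proposition}

\proof
We work on the orbifold $Y_*$, with the nef line bundle $\mathcal M=-(K+E)\equiv\gamma F$. By (b) it is trivial on each edge. The curve $F\cap E$ is connected and misses the edges, so it lies on one component $E'$. There $\mathcal M$ is big, because $\sum N_jF^2E_j>0$. Let $C_j$ be the union of the edges in $E_j$, and $C'$ that in $E'$.

We first find on each component a section of $\mathcal M$ with no zero on the edges. On $E'$ this follows from $H^1(\mathcal M-C')=H^1(K_{E'}+2\mathcal M)=0$. On $E_j\ne E'$ the bundle $\mathcal M$ is numerically trivial, so it suffices that $K_{E_j}+C_j$ have a section. The surface $E_j$ is birationally ruled and contains an elliptic curve, so its irregularity is at most $1$. The residue sequence gives the section if $C_j$ has two components or more. If it has one, all the divisors supported on $E$ restrict to multiples of $C_j$, so $C_j$ is ample. Then $E_j$ is log del Pezzo, its irregularity is $0$, and the section exists again.

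These sections glue along the tree. The result lifts to $Y_*$, because $H^1(\mathcal M-E)=H^1(K+2\mathcal M)=0$. We get a function $g$ with $\dv\,g=\sum A_jE_j+F_g$, where $F_g$ meets only $E'$ and misses the edges.

Consider the residue of $\Omega/g$ on the minimal resolution of $E'$. It has no zero, and its polar divisor contains $C'$ and the big divisor cut by $F_g$. So $K+C'$ has no section, and the surface is ruled over an elliptic curve. The horizontal part of the polar divisor consists of $C'$ and one more curve, both sections. On a relatively minimal model, adjunction on these elliptic sections shows that they are disjoint and that there is no other pole. Hence $F_g\cap E'$ is an elliptic curve, smooth and reduced in the charts.

It follows that $g=0$ is an isolated log canonical singularity with an elliptic exceptional curve. So it is simple elliptic, and we choose coordinates in which $g$ is quasi-homogeneous. The dual graph of $E+F_g$ is the segment of the $v_\theta$, with $F_g$ at $\theta=\infty$. Thus $E'$ is the component with the largest $\theta$, and $\theta>\deg g$.

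Write $f=P(x,y,z,g)$, where the lowest part $P_0$ of $P$ represents the initial form of $f$ for $v_\theta$. We have $v_{\theta'}(f)=\theta'/\gamma$ for $\deg g\le\theta'\le\theta$. So $P_0$ contains $u^k$ with $k=1/\gamma>1$.

Since $v_{\theta'}/\theta'\ge v_\theta/\theta$, the sections of $l\mathcal M$ are the functions with $v_\theta\ge l\theta$. The ample model of $\mathcal M$ therefore has exceptional divisor $\mathrm{Proj}\,\C[x,y,z,u]/(g)$. The morphism from $Y_*$ to it is crepant for $L_1$. It contracts $C'$ to the vertex $[0:0:0:1]$, and does not contract the irreducible curve $F\cap E'$. So the pair defined by $P_0=0$ on this divisor is plt away from the vertex. This means that $g=P_0=0$ is smooth outside the origin.
\endproof

\begin{lemma}\label{converse}
If $f$ is of elliptic type, then $\gamma=1/k$ and $H=0$. Its spectrum is not that of a quasi-homogeneous singularity.
\end{lemma}

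\proof
Make the weighted blow-up of the origin, with divisor $E_1$. Extract $v_\theta$, and resolve the transversal cyclic singularities along the double curve. All the $u_j$ equal $1/k$. The divisor $F$ meets only the component of $v_\theta$, transversally in the charts and away from the edges. So $(Y,E+F)$ is dlt and $\gamma=1/k$.

The edges are elliptic curves with $\beta_C=0$. For $j\ne1$ the strata of $E_j^*$ are fibred over an elliptic curve, so $\int\tau_q=0$. On $E_1^*$ this integral is the sum of the weights, that is $\deg g$, and $N_1=k\deg g$. Formula (\ref{dlt}) gives $H=1/k-1/k=0$.

On this model we read that $\mathcal J(f^s)=\{v_\theta>(s-\gamma)k\theta\}$ for $s<1$. Let $q_1,q_2,q_3$ be the weights. Modulo exponents $\ge1/k$,
$$\sum_iz^{\alpha_i-\alpha_1}\equiv\frac{1-z^{\deg g/k\theta}}{\prod_l(1-z^{q_l/k\theta})}.$$
For a quasi-homogeneous singularity with weights $w_l\le1/2$ this sum is $\prod(1-z^{1-w_l})/(1-z^{w_l})$. An expansion as a product of powers of the $1-z^a$ is unique. The first expression has a numerator factor with $a<1/k\le1/2$, and the second has none.
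\endproof

\begin{theorem}\label{main}
Let $f:(\C^3,0)\to(\C,0)$ be an isolated singularity. Then
$$V\le\frac{\alpha_\mu-\alpha_1}{12}.$$
Equality holds if and only if $f$ is semi-quasi-homogeneous in suitable coordinates or $f$ is of elliptic type. These two cases exclude each other.
\end{theorem}

\proof
A semi-quasi-homogeneous germ has the spectrum of its principal part, and so gives equality by \cite{H}. Germs of elliptic type are covered by Lemma \ref{converse}.

If $\gamma<1$ we have seen that $H\ge0$, and Propositions \ref{one} and \ref{several} describe the case $H=0$. If $\gamma\ge1$, the surface $f=0$ is log canonical. It is then simple or simple elliptic, hence quasi-homogeneous, or it is a cusp $T_{pqr}$. For a cusp $H=1-\frac1p-\frac1q-\frac1r>0$, see \cite[3.3]{BKL2}.
\endproof

\begin{corollary}\label{rigid}
If an isolated singularity in three variables has the spectrum of a quasi-homogeneous one, then it is semi-quasi-homogeneous in suitable coordinates. In particular, if one member of a connected $\mu$-constant family of such singularities is semi-quasi-homogeneous, then all of them are.
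\end{corollary}

\proof
Equality holds in Theorem \ref{main}, and Lemma \ref{converse} excludes the elliptic type. The spectrum is constant in a connected $\mu$-constant family.
\endproof

\end{document}
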